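# THE FIBONACCI CYCLE IS HYPERBOLIC FOR EVERY REAL CRITICALITY LARGER THAN TWO

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smania proved that the period two cycle of the Fibonacci renormalization operator is hyperbolic when the criticality is an even integer larger than two. We prove that, for every real criticality $\ell>2$, there is exactly one self-similar Fibonacci cycle, and that it is hyperbolic with a one-dimensional unstable manifold. For $\ell>6$, neutral eigenvalues are excluded by a weighted $L^2$ inequality for quadratic differentials, which does not require $|x|^\ell$ to be a branched covering. For $\ell\le6$ they are excluded by real estimates. The proof is not computer assisted.

## 1. Introduction and results

Let $f$ be a unimodal map with Fibonacci combinatorics, given by $|x|^\ell$ followed by a diffeomorphism. Let $S_n$ be the Fibonacci numbers, and let $F_n=\pm f^{S_n}$ near $0$, with the sign chosen so that $F_n(0)>0$. Up to signs and scale, $F_n$ and $F_{n-1}$ are the two branches of the $n$th Fibonacci renormalization of $f$ [LM]. They satisfy $F_{n+1}=-F_{n-1}\circ F_n$. If we write $F_n(x)=U_n^{-1}(|x|^\ell)$ and $\rho(y)=y^{1/\ell}$, this becomes

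$$U_{n+1}(y)=U_n\circ\rho\circ U_{n-1}(-y).\tag{1}$$

We study the self-similar solutions $U_n(y)=\lambda^{n\ell}U(y/\lambda^n)$. For $0<\lambda<1$ put

$$a=\lambda^2,\quad \tau=\lambda^\ell,\quad J=[-a,1],\quad A(y)=-ay,\quad \Phi=\lambda^{-1}\rho\circ U\circ A.$$

**Definition 1.1.** *A **Fibonacci fixed point** of criticality $\ell$ is a pair $(\lambda,U)$ such that*

- *$U$ is $C^2$ and $U'<0$ near $J$, with $U(1)=0$ and $U(-a)=\tau$;*
- *$U\circ\Phi=\tau U$ near $J$;*
- *$A(J)$ and $\Phi(J)$ are disjoint.*

The last condition says that the two branches have disjoint domains. We identify functions which agree on $J$. When the signs are restored, a fixed point becomes a period two orbit whose two maps differ by the sign of the noncentral branch. This is a **Fibonacci cycle**.

**Theorem 1** (Uniqueness). *For every real $\ell>2$ there is exactly one Fibonacci fixed point. It depends analytically on $\ell$, and $U$ extends univalently to $\Omega=(\mathbb C\setminus\mathbb R)\cup(-1/a,1/a^2)$.*

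Let $\mathcal B(r)$ be the Banach space of functions holomorphic in $|y|<r$ and continuous up to the boundary. Fix $1<r<r'$ with $1/\lambda<r'<1/a$. Consider pairs $(U_0,U_1)\in\mathcal B(r)\times\mathcal B(\lambda r')$ close to the fixed point, with $U_0(1)=0$. Let $c$ be the zero of $U_1$, and define $U_2$ by (1). The **Fibonacci renormalization operator** is

$$\mathcal R(U_0,U_1)=\big(c^{-\ell}U_1(c\,\cdot),\ c^{-\ell}U_2(c\,\cdot)\big).$$

**Theorem 2** (Hyperbolicity). *For every real $\ell>2$, $\mathcal R$ is a compact analytic operator near the Fibonacci fixed point. Its derivative there has a simple eigenvalue $\gamma_\ell>1$, and the rest of the spectrum lies in the open unit disc. So the Fibonacci cycle is hyperbolic, with a stable manifold of codimension one.*

**Remark 1.1.** The usual local universality follows, as in [CEL]. On the stable manifold, the ratios of consecutive closest returns converge exponentially to $\lambda$. In transversal families the parameter scaling is $\gamma_\ell$.

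For even $\ell\geq4$, the cycle was found by van Strien & Nowicki [vSN], its self-similar form by Buff [Bu], and its hyperbolicity by Smania [Sm]. Existence for real exponents goes back to Epstein [E1, E2], and we do not claim that part as new.

Dudko & Gaidashev [DG] obtained existence and hyperbolicity for $\ell=3.8$ and $\ell=5.1$ with computer assistance. They state uniqueness for all $\ell>2$ as a conjecture, and raise the problem of an analytic proof of hyperbolicity. Theorem 2 solves that problem. Theorem 1 proves the conjecture for cycles of the self-similar form with which they work.

For the classical unimodal operator, periodic points exist for all exponents (Martens [Ma]). Hyperbolicity has been extended by perturbation to exponents near even integers (Cruz & Smania [CS], Gorbovickis & Yampolsky [GY]).

**Remark 1.2.** For even $\ell$, [Sm] also allows perturbations which are not even functions, and shows that every real analytic Fibonacci map converges to the cycle. We do not extend this global convergence to other exponents. See section 13.

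## 2. Outline of the work

Section 4 shows that the fixed points form a compact set over each compact range of $\ell$. Parts 1 and 2 show that no fixed point has an eigenvalue of modulus one, for $\ell>6$ and for $2<\ell\le6$ respectively. Hence the number of fixed points and their unstable dimensions do not depend on $\ell$. In Part 3 we compute both as $\ell\to2$.

## 3. Motivation

For even $\ell$, the plane is tiled by sectors which $y^\ell$ maps onto half-planes. So the push-forward of quadratic differentials does not increase their mass. This is Thurston's contraction principle ([DH], see also [Ts]). For other $\ell$, a fraction of a sector is left over. Levin, Shen & van Strien [LSvS] deal with some finite combinatorics and large $\ell$ by confining holomorphic motions to sectors.

We place the leftover around the imaginary axis, far from the singularities, and measure a differential $Q$ by $\int|Q|^2/w$ for an invariant weight $w$. In logarithmic coordinates, self-similarity makes $w$ periodic and almost constant on horizontal lines. The loss caused by the leftover can then be compared with the cancellation in the adjacent sectors, one Fourier mode at a time.

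## 4. Preliminaries

Throughout, $(\lambda,U)$ is a Fibonacci fixed point, and

$$T=\log(1/\tau),\qquad b=-U'/U,\qquad Z=U/U'.$$

We have $\Phi'=(a/\ell)\,\Phi\cdot b\circ A$ and $\Phi'(1)=\tau$, so

$$\ell a^{\ell/2-1}=b(-a).\tag{2}$$

Since $a^2<\Phi(-a)$, we have $U(a^2)>U(\Phi(-a))=\tau^2$. That is,

$$\Phi(J)\subset(\lambda,1].\tag{3}$$

### 4.1. The Epstein class

The next lemma follows the decomposition method of Sullivan and Martens (see [dMvS], [Ma]).

**Lemma 4.1.** *$U$ and $\Phi$ extend univalently to $\Omega$. Moreover $\Phi$ maps the disc $|y|<1/a$ into the disc with diameter $(0,1/\lambda)$.*

*Proof.* For small $\delta>0$, the interval $J'=(1+\delta)J$ contains the disjoint intervals $A(J')$ and $\Phi(J')$. Substitute the identity $U=\tau^{-1}U\circ\lambda^{-1}\rho\circ U\circ A$ into itself repeatedly. This writes $U|J'$ as a composition of affine maps, copies of $\rho$, and the restrictions of $U$ to the $2^k$ disjoint intervals $g(J')$, where $g$ is a composition of $k$ maps $A,\Phi$. The part of the composition which precedes $U|g(J')$ is $g$.

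The map $\rho^{-1}$ has negative Schwarzian derivative, and $U$ distorts cross-ratios on an interval $I$ by a factor $e^{O(|I|)}$. So $g^{-1}$ shrinks cross-ratios by at most a fixed factor. By the real Koebe principle [dMvS, IV.1], the maps $g$ have uniformly bounded distortion on $J$. Thus $g(A(J)\cup\Phi(J))$ misses a definite proportion of $g(J)$, and $\sum_g|g(J)|\to0$.

Replace each factor $U|g(J)$ by the affine map with the same boundary values. In the coordinates $\log\frac{y-y_1}{y_2-y}$ on the successive intervals $(y_1,y_2)$, this changes the factor by $O(|g(J)|)$, while affine maps and $\rho$ are $1$-Lipschitz. So the new compositions converge to $U$ on $J$. They form a normal family of univalent maps on $(\mathbb C\setminus\mathbb R)\cup(-a,1)$, so $U$ is univalent there.

The functional equation extends $U$ across $(-1/a,1)$, with $U(-1/a)=U(0)/\tau$. Hence $\Phi$ is univalent on $\Omega$, with real range $(0,\Phi(0)/\lambda)$. So $\Phi(\Omega)\subset\Omega$, and $U=U'(1)\lim\tau^{-n}(\Phi^n-1)$ is univalent on $\Omega$. The last assertion is the Schwarz lemma for slit planes. □

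**Lemma 4.2.** *For $y\in[-a,1)$,*

$$\frac1{1-y}-\frac{a^2}{1-a^2y}\le b(y)\le\frac1{1-y}+\frac a{1+ay}.\tag{4}$$

*Consequently*

$$\frac{1-a}{1+a^3}\le\ell a^{\ell/2-1}\le\frac1{1-a^2},\qquad \lambda^\ell(1+\lambda+\dots+\lambda^4)\le1.\tag{5}$$

*The fixed points with $\ell$ in a compact subset of $(2,\infty)$ form a compact set.*

*Proof.* On the upper half-plane, $-\log U$ has imaginary part in $(0,\pi)$. Its Herglotz representation gives $b(y)=\int\varrho(x)(x-y)^{-2}dx$, where $0\le\varrho\le1$, $\varrho=0$ on $(-1/a,1)$ and $\varrho=1$ on $(1,1/a^2)$. This gives (4). Then (5) follows from (2) and from $T=\int_0^{\Phi(0)}b\ge\int_0^\lambda b$.

By (5), $a$ stays away from $0$ and $1$. The normalized univalent maps $U$ form a normal family, and by (3) their limits satisfy the disjointness condition. □

### 4.2. The derivative

By Lemma 4.1, $\mathcal R$ is well defined and analytic. Both of its components extend to larger discs, so it is compact.

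For a vector field $W$, put $g^*W=W\circ g/g'$. Write a variation of $U_n$ as $U_n'(y)\lambda^nW_n(y/\lambda^n)$. The linearization of (1) is

$$\mathcal L(W_0,W_1)=(W_1,\ \Phi^*W_1+A^*W_0).$$

We have

$$\Phi^*Z=Z,\qquad\Phi^*y=\ell A^*Z,\qquad A^*y=y.\tag{6}$$

Rescaling corresponds to the fixed vector $(W_*,W_*)$, where $W_*=y-\ell Z$. This vector is transversal to the slice $U_0(1)=0$. Therefore **$D\mathcal R$ is conjugate to $\mathcal L$ modulo the line $\mathbb C(W_*,W_*)$.**

The maps $A$ and $\Phi$ preserve $J$ and send the disc $|y|<1/a$ compactly into itself. So long compositions of them send this disc into any given neighborhood of $J$. This has two consequences. The nonzero spectrum, with multiplicities, does not depend on the discs used. Also, an eigenfunctional with nonzero eigenvalue is continuous for the sup norm on any small neighborhood of $J$.

# Part 1. Criticalities larger than six

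In this part $\ell=2m+2\theta$, where $m\ge3$ is an integer and $0<\theta\le1$.

## 5. A Markov family of inverse branches

The maps $U_n(y)=\tau^nU(y/\lambda^n)$, $n\in\mathbb Z$, are univalent self-maps of $\mathbb C\setminus\mathbb R$ satisfying (1). They play the role of the Fibonacci tower of [vSN] and [Sm].

Fix $j\in\{m-1,m\}$. On the two sectors $|\arg(\pm y)|<j\pi/\ell$, put $\Pi(y)=(\pm y)^\ell$. The set $\Pi^{-1}(\mathbb C\setminus\mathbb R)$ consists of $4j$ sectors, each mapped conformally onto a half-plane. We call the inverse branches **roots**. They include $\pm\rho$ on each half-plane, and the negative of a root is a root. The leftover is

$$M_j=\{j\pi/\ell<\arg y<\pi-j\pi/\ell\}.$$

A **word** is a composition $U_{n_0}\sigma_1U_{n_1}\cdots\sigma_kU_{n_k}(\pm\mathrm{id})$ defined on a half-plane, where $k\ge0$ and the $\sigma_i$ are roots. Let $\mathcal S_j$ be the set of maps on the upper half-plane which are given by words.

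**Lemma 5.1.** *If the images of two words meet, then one of them equals the other composed on the right with $\pm\mathrm{id}$, or with $\sigma\psi$ for a root $\sigma$ and a word $\psi$.*

*Proof.* By (1), for $k\ge1$,

$$U_{n+k}=U_n\,\rho\,U_{n-1}(-\rho)U_n(-\rho)\cdots(-\rho)U_{n+k-2}(-\mathrm{id}),\tag{7}$$

with $k-1$ factors $-\rho$. Call $i$ a descent of a word if $n_{i+1}<n_i$. We use induction on the total number of descents of the two words, and then on their total length.

Let $\psi_1,\psi_2$ start with $U_n,U_{n+k}$, where $k\ge0$. If $\psi_1=U_n(\pm\mathrm{id})$, the claim follows from (7). The case $\psi_2=U_n(\pm\mathrm{id})$ is symmetric.

Otherwise, expand the first letter of $\psi_2$ by (7) if $k\ge1$. By injectivity, both words now start with the same $U_n\sigma$. Cancel it. No descent is created, and for $k\le1$ the total length drops.

For $k\ge2$, the rest of $\psi_2$ starts with $U_{n-1}(-\rho)$. By (7), its image misses that of every $U_i$ with $i\ge n$. So the second index of $\psi_1$ is less than $n$, and a descent has been removed. □

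**Corollary 5.1.**

1. *The sets $\psi(M_j)$, $\psi\in\mathcal S_j$, are disjoint.*
2. *If $\psi(M_j)$ meets $U_n(\mathbb C\setminus\mathbb R)$, then $\psi=U_n(\pm\mathrm{id})$ or $\psi=U_n\sigma\psi_1$ with $\psi_1\in\mathcal S_j$.*
3. *Each element of $\mathcal S_m$ either lies in $\mathcal S_{m-1}$, or is uniquely of the form $\psi\sigma\psi_1$, but not both. Here $\psi\in\mathcal S_m$, $\psi_1\in\mathcal S_{m-1}$, and $\sigma$ is one of the two **inner roots**, those with image in $M_{m-1}$.*

*Proof.* The first two items hold because images of roots miss $M_j$. For the third, cut a word at each inner root or negative of one, and absorb the signs into the blocks. The blocks lie in $\mathcal S_{m-1}$. By item 1 for $j=m-1$, the blocks and the inner roots are determined successively from the left by the image of $M_m$. □

We now pass to logarithmic coordinates. In the source we use $s=\frac\ell\pi\log(y/i)=t+ix$. In the target we use $z=\frac1\pi\log(\cdot)-i(m+1)$ modulo $2i$, with $|\operatorname{Im}z|\le1$. Then:

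- The upper half-plane is $|x|<\ell/2$, while $M_m=\{|x|<\theta\}$ and $M_{m-1}=\{|x|<\theta+1\}$.
- The punctured $y$-plane modulo $y\mapsto-y$ is $\mathbb C/i\ell\mathbb Z$. On $\theta-\ell<x<-\theta$ we have $\Pi(s)=s+i(\theta+1)$.
- The inner roots are $\sigma(z)=z\mp i(\theta+1)$ on $0<\pm\operatorname{Im}z<1$. Each $\psi$ takes values in one of these two strips.
- Multiplication by $\lambda$ in the source, and by $\tau$ in the target, both become translation by $-P$, where $P=T/\pi$.

The family $\mathcal S_j$ is invariant under $\psi\mapsto\psi(\cdot+P)-P$ and under $\psi\mapsto\overline{\psi(\bar s)}$.

We denote by $\langle\cdot\rangle$ the mean of a $P$-periodic function on a horizontal line. By Corollary 5.1(1), for $P$-periodic $F\ge0$,

$$\int_{|x|<\ell/2-j}\Big\langle\sum_{\psi\in\mathcal S_j}F\circ\psi\,|\psi'|^2\Big\rangle dx\le\int_{-1}^1\langle F\rangle\,dx.\tag{8}$$

By the Koebe distortion theorem, $\sum|\psi'|^2$ therefore converges locally uniformly in $|x|<\ell/2$.

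## 6. The quadratic differential of a neutral eigenvalue

**Proposition 6.1.** *Suppose that $D\mathcal R$ has an eigenvalue $\zeta$ with $|\zeta|=1$. Let $\Xi=\{\xi\in\mathbb R: e^{-i\xi P}=\zeta\}$. Then there is a nonconstant series $Q(s)=\sum_{\xi\in\Xi}c_\xi e^{-i\xi s}$, absolutely convergent in $|x|<\ell/2-1$, such that*

$$Q=\sum_{\psi\in\mathcal S_m}p\circ\psi\cdot(\psi')^2,\qquad p(z)=\sum_{\xi\in\Xi}c_\xi\frac{\sinh\theta\xi}{\sinh\xi}e^{-i\xi z}.\tag{9}$$

*At $\xi=0$ the quotient is read as $\theta$.*

*Proof.* Let $\Lambda\ne0$ be a functional with $\Lambda\mathcal L=\zeta\Lambda$ and $\Lambda(W_*,W_*)=0$. Then $\Lambda(0,\cdot)\neq0$, because $\zeta\Lambda(W,0)=\Lambda(0,A^*W)$. For a holomorphic vector field $h$ on $|\arg y|<\pi/\ell$, put $\Gamma(h)=\Lambda(0,\Phi^*h)$. Let

$$\Gamma_\xi=\Gamma\big(e^{i\xi(s+i\ell/2)}\partial_s\big)=O(e^{|\xi|}),\qquad c_\xi=\frac{\Gamma_\xi}{\sinh(\ell\xi/2)}\quad(\xi\ne0).$$

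So $Q$ converges as stated, and $p$ is bounded.

If $\zeta=1$, then $\Gamma_0=0$, since $(0,\Phi^*y)=(\mathcal L-1)(y,y)$. By (3), $\Phi(J)$ has length less than $P$ in the coordinate $s$. By Runge's theorem, combinations of the $e^{i\xi s}$ approximate every function holomorphic near $\Phi(J)$. By section 4.2, the $\Gamma_\xi$ cannot all vanish. So $Q$ is not constant.

Let $u$ be a bounded Beltrami field on $M_m$ with $u(s-P)=\zeta u(s)$. Define $\nu=\psi_*u$ on each $\psi(M_m)$, and $\nu=0$ elsewhere. Define $\mu$ on $\mathbb C/i\ell\mathbb Z$ by $\mu=u$ on $M_m$ and $\mu=\Pi^*\nu$ elsewhere. Both fields are bounded and have the same multiplier $\zeta$ as $u$. By Corollary 5.1(2),

$$U_n^*\nu=\mu\quad\text{for all }n.$$

Write $(u,g)=\int_{-\theta}^\theta\langle ug\rangle dx$ and $(\nu,g)=\int_{-1}^1\langle\nu g\rangle dx$. Solve $\bar\partial X=\nu$ and $\bar\partial Y=\mu$ on the two cylinders. If $\zeta\ne1$, there are continuous solutions with multiplier $\zeta$. If $\zeta=1$, there are solutions which are periodic up to a multiple of $\operatorname{Re}z$, respectively $\operatorname{Re}s$. The two multiples agree exactly when

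$$(u,1)=\theta\,(\nu,1).\tag{10}$$

When $\zeta=1$ we assume (10) for the moment.

The vector fields $w_n=U_n^*X-Y$ are continuous on $\lambda^n\Omega$ and holomorphic off $\mathbb R$, hence holomorphic. The field $h=Y-\Pi^*X$ is holomorphic on $|\arg y|<m\pi/\ell$ and has multiplier $\zeta$. Let $\phi(y)=\rho(U_0(-y))$. Since $\Pi\circ\phi(y)=U_0(-y)$ and $Y$ is invariant under $y\mapsto-y$, equation (1) gives

$$w_2=\phi^*w_1+(-\mathrm{id})^*w_0+\phi^*h.$$

The rescaled fields $W_n(y)=\lambda^{-n}w_n(\lambda^ny)$ satisfy $W_{n+1}=\zeta W_n+CW_*$ for a constant $C$, which is zero unless $\zeta=1$. Also $\phi(ay)=\lambda\Phi(y)$. Hence

$$(\zeta-\mathcal L)(W_0,W_1)=(0,\zeta\Phi^*h)\quad\text{modulo }(W_*,W_*),$$

and so $\Gamma(h)=0$.

Write $h=\sum h_\xi e^{i\xi(s+i\ell/2)}\partial_s$. For $\xi\ne0$, let $X_\xi$ be the coefficient of $e^{i\xi t}$ in $X(t+i)=X(t-i)$, with the linear term removed. Integrating the two $\bar\partial$-equations over $|\operatorname{Im}z|<1$ and over $M_m$ gives

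$$-i(\nu,e^{-i\xi z})=X_\xi\sinh\xi,\qquad-i(u,e^{-i\xi s})=X_\xi\sinh\theta\xi+h_\xi\sinh(\ell\xi/2).$$

So the relation $\sum\Gamma_\xi h_\xi=0$ reads $(u,Q)=(\nu,p)$.

When $\zeta=1$, we have proved this with $c_0=0$ on the kernel of the functional $u\mapsto(u,1)-\theta(\nu,1)$. It therefore holds for all $u$ with a suitable $c_0$.

Finally, $(\nu,p)=(u,\sum p\circ\psi\,(\psi')^2)$. As $u$ is arbitrary, (9) holds on $M_m$, and then on the larger strip by analytic continuation. □

## 7. An invariant weight

Put $\omega(x)=\langle\sum_{\mathcal S_m}|\psi'|^2\rangle$ and

$$f(\varphi)=\sec^2\varphi\,(8\sec^4\varphi-8\sec^2\varphi+1)=\sec^2\varphi\cosh4g(\varphi),\qquad g(\varphi)=\int_0^\varphi\sec.$$

The function $f$ is even and log-convex, and $f'/f=2\tan\varphi+4\sec\varphi\tanh4g$.

**Lemma 7.1.** *The function $\omega$ is even. For $x\ge0$ it is nondecreasing, and $\omega(x)/f(\pi x/\ell)$ is nonincreasing. For $0\le\eta\le1$,*

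$$\omega(\theta+\eta)\le(1+1.4\theta)\,e^{5\eta/2}\,\frac1\theta\int_0^\theta\omega.\tag{11}$$

*Proof.* Let $\varphi=\pi x/\ell\ge0$. Koebe's inequality on the strip reads $|\psi''/\psi'|\le\frac\pi\ell(2+\sin\varphi)\sec\varphi$. Since $\omega''=4\langle\sum|\psi''|^2\rangle$, we get

$$0\le d^2\omega/d\varphi^2\le4(2+\sin\varphi)^2\sec^2\varphi\cdot\omega.$$

On the other hand,

$$f''/f=(18+4\sin^2\varphi+20\sin\varphi\tanh4g)\sec^2\varphi\ge4(2+\sin\varphi)^2\sec^2\varphi,$$

because $\tanh4g\ge4\sin\varphi/(1+4\sin\varphi)$. Both functions have zero derivative at $0$, so Sturm comparison gives the monotonicity statements.

Let $D=\ell/2-x$. We obtain $\omega'/\omega\le2\chi(\pi D/\ell)/D$, where $\chi(u)=u(2+\cos u)/\sin u$. The Taylor coefficients of $\chi$ are nonnegative, so $\chi$ increases on $(0,\pi/2]$ up to $\chi(\pi/2)=\pi$.

On $[0,\theta]$ we have $D\ge3$, so $\omega'/\omega\le\kappa:=2\pi/3$. This gives the factor $\kappa\theta/(1-e^{-\kappa\theta})\le1+1.4\theta$.

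At $x=\theta+\eta$ we have $D\ge3-\eta$. So $\omega'/\omega$ is at most the bound for $\ell=6$ and $D=3-\eta$, which is $\frac\pi6(2\tan+4\sec)(\pi\eta/6)$. This increases in $\eta$, and its integral over $[0,1]$ is $\log12<5/2$. □

**Proposition 7.1.** *There is a $P$-periodic function $\varpi$ with $\langle\varpi\rangle=1$ and $|\varpi-1|\le0.02$, such that the weight*

$$w=\sum_{\psi\in\mathcal S_m}\varpi(\operatorname{Re}\psi)\,|\psi'|^2$$

*has the following properties.*

- *The function $v(t)=\int_0^\theta w(t+ix)\,dx$ equals $\bar v\,\varpi(t)$, for a constant $0<\bar v\le1$.*
- *$|w/\langle w\rangle-1|\le0.09$ for $|x|\le\theta+1$.*

*Proof.* Let $d=\max(1,\ell/8)$. We first show that $T\le3.6d$. By monotonicity in $a$, it suffices to check that the first inequality in (5) fails at $a=e^{-7.2d/\ell}$.

For $\ell\ge8$ we have $\ell a^{\ell/2-1}\le8a^3<0.54<(1-a)/(1+a^3)$. For $6\le\ell\le8$ we need $\ell e^{-3.6}<a(1-a)/(1+a^3)$. Both sides increase with $\ell$. On $[6,7]$ they are separated by $0.2$, and on $[7,8]$ by $0.219$.

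Hence $q:=e^{-2\pi d/P}\le1/240$.

Next put $C(x,h)=\sqrt{\omega(x+h)\omega(x-h)}/\omega(x)$. We claim that

$$C(x,2d)\le388\quad(0\le x\le\theta),\qquad C(x,d)\le8.05\quad(0\le x\le\theta+1).$$

Let $\varphi_0=\pi d/\ell\in[\pi/8,\pi/6]$. In both cases $x+h\le\ell/2-d$. We use Lemma 7.1 and the log-convexity of $f$.

- We have $C(x,2d)^2\le f(\pi/2-\varphi_0)f(2\varphi_0)\le\max(388^2,\ 2182\cdot34)=388^2$.
- For $x\le d/2$, we have $C(x,d)^2\le f(\pi/4)f(\pi/12)<60$.
- For $x\ge d/2$, we have $C(x,d)^2\le\omega(x+d)/\omega(x)$. Integrating $2\tan+4\sec$ over $[\pi/2-2\varphi_0,\pi/2-\varphi_0]$ bounds this by $4(1+\cos\varphi_0)^4/\cos^2\varphi_0<64.7$.

Consider the compact convex set of real $P$-periodic functions $\varpi$ with mean one and

$$\sum_{k\ne0}|\hat\varpi_k|q^{-|k|/2}\le0.3.$$

They satisfy $|\varpi-1|\le0.02$ on $\mathbb R$ and $|\varpi|\le1.3$ on $|\operatorname{Im}t|\le1/2$. For such $\varpi$, the formula

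$$w=\sum_\psi\varpi\Big(\tfrac12\big[\psi(t+ix)+\overline{\psi(\bar t+ix)}\big]\Big)\,\psi'(t+ix)\,\overline{\psi'(\bar t+ix)}$$

extends $w$ holomorphically in $t$ to $|\operatorname{Im}t|<\ell/2-|x|$. Indeed, the argument of $\varpi$ has imaginary part in $(-1/2,1/2)$. Shift the contour by $\pm ih$ and apply the Cauchy–Schwarz inequality. This gives

$$|\hat w_k(x)|\le1.3\,C(x,h)\,q^{|k|h/d}\,\omega(x),\qquad\text{while}\qquad\langle w\rangle\ge0.98\,\omega(x).$$

With $h=2d$, the continuous map $\varpi\mapsto v/\langle v\rangle$ preserves our set, because

$$\frac{2\cdot1.3\cdot388}{0.98}\cdot\frac{q^{3/2}}{1-q^{3/2}}<0.3.$$

Schauder's theorem gives a fixed point. Since $w$ is even in $x$, (8) gives $\bar v\le1$. With $h=d$ we get $|w/\langle w\rangle-1|\le2\cdot1.3\cdot8.05/(0.98\cdot239)<0.09$. □

## 8. Absence of neutral eigenvalues

**Proposition 8.1.** *If $\ell>6$, then $D\mathcal R$ has no eigenvalue of modulus one.*

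*Proof.* Suppose it has one, and take $Q$ and $p$ from Proposition 6.1.

**Step 1: an inequality forced by invariance.** Put $\Theta=p+Q\circ\sigma$ and $w_1=\varpi+w\circ\sigma$, where $\sigma$ denotes the inner roots. By Corollary 5.1(3),

$$Q=\sum_{\mathcal S_{m-1}}\Theta\circ\psi\,(\psi')^2,\qquad w=\sum_{\mathcal S_{m-1}}w_1\circ\psi\,|\psi'|^2.$$

By the Cauchy–Schwarz inequality, (8), and $v\le\varpi$,

$$\int_{-\theta-1}^{\theta+1}\Big\langle\frac{|Q|^2}w\Big\rangle dx\le\int_{-1}^1\Big\langle\frac{|\Theta|^2}{v+w\circ\sigma}\Big\rangle dx.\tag{12}$$

Write $Q(t\pm ix)=\alpha\pm\beta$ and $p(t\mp i(1-\eta))=\alpha_1\mp\beta_1$. The coefficients of $c_\xi e^{-i\xi t}$ in $\alpha,\beta,\alpha_1,\beta_1$ are, respectively,

$$\cosh\xi x,\quad\sinh\xi x,\quad\frac{\sinh\theta\xi}{\sinh\xi}\cosh\xi(1-\eta),\quad\frac{\sinh\theta\xi}{\sinh\xi}\sinh\xi(1-\eta).$$

In integrals over $\eta$, we evaluate $\alpha,\beta,w$ at $x=\theta+\eta$. Then (12) reads

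$$\int_0^{\theta+1}\Big\langle\frac{|\alpha|^2+|\beta|^2}w\Big\rangle dx\le\int_0^1\Big\langle\frac{|\alpha+\alpha_1|^2+|\beta-\beta_1|^2}{w+v}\Big\rangle d\eta.$$

The key identity is $\int_0^1\alpha_1\,d\eta=\int_0^\theta\alpha\,dx$. Call this function $\alpha_0(t)$. By Cauchy–Schwarz,

$$\frac{|\alpha+\alpha_1|^2}{w+v}\le\frac{|\alpha|^2}w+\frac{|\alpha_1|^2}v,\qquad\frac{|\alpha_0|^2}v\le\int_0^\theta\frac{|\alpha|^2}w\,dx.$$

We conclude that

$$\int_0^1\Big\langle\frac{|\beta|^2}w-\frac{|\beta-\beta_1|^2}{w+v}\Big\rangle d\eta\le\int_0^1\Big\langle\frac{|\alpha_1-\alpha_0|^2}v\Big\rangle d\eta.\tag{13}$$

The constant mode has disappeared. We will show that (13) fails for nonconstant $Q$.

**Step 2: reduction to one frequency.** Let $\varepsilon=0.09$, $\bar w=\langle w\rangle$ and $\|\cdot\|^2=\langle|\cdot|^2\rangle$. The expression averaged on the left of (13) is

$$\frac{(v/w)|\beta|^2+\operatorname{Re}\big((2\beta-\beta_1)\overline{\beta_1}\big)}{w+v}.$$

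The function $1/(w+v)$ lies between $(1-\varepsilon)K$ and $(1+\varepsilon)K$, where $K=1/((1-\varepsilon^2)(\bar w+\bar v))$. In each frequency the ratio of $\beta_1$ to $\beta$ lies in $[0,1]$. Hence $\langle(2\beta-\beta_1)\overline{\beta_1}\rangle\ge0$ and $\|2\beta-\beta_1\|\le2\|\beta\|$. So the average is at least

$$K\Big[0.81\frac{\bar v}{\bar w}\|\beta\|^2+\langle(2\beta-\beta_1)\overline{\beta_1}\rangle-2\varepsilon\|\beta\|\|\beta_1\|\Big].$$

We bound the last term by $0.4(\bar v/\bar w)\|\beta\|^2+2.5\varepsilon^2(\bar w/\bar v)\|\beta_1\|^2$. The average is then at least

$$\frac{0.41(\bar v/\bar w)\|\beta\|^2+\langle(2\beta-\beta_1)\overline{\beta_1}\rangle}{\bar w+\bar v}-\frac{0.021}{\bar v}\|\beta_1\|^2.$$

Put $R(\eta)=\theta\bar w/\bar v$ and

$$r_0=\frac{\sinh\xi\eta}\xi,\qquad r_1=\frac{\theta\sinh\xi(\theta+\eta)}{\sinh\xi\theta},\qquad r_2=\frac{\sinh\xi(1-\eta)}{\sinh\xi}.$$

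By Parseval's identity, (13) is contradicted once we prove, for all $\xi>0$, that

$$0.41\int_0^1\frac{r_1^2\,d\eta}{R(R+\theta)}+\int_0^1\frac{2r_1r_2-\theta r_2^2}{R+\theta}\,d\eta>\frac{I_3}{0.98}+0.021\,I_4.\tag{14}$$

Here $I_4=\int_0^1r_2^2\,d\eta$, and $I_3$ is the variance of $\cosh\xi\eta/\sinh\xi$ on $[0,1]$:

$$I_3=\frac{\coth\xi}{2\xi}+\frac1{2\sinh^2\xi}-\frac1{\xi^2}=\sum_{n\ge1}\frac{2\xi^2}{(\xi^2+n^2\pi^2)^2}.$$

**Step 3: proof of (14).** Since $0.98\,\omega\le\bar w\le1.02\,\omega$, (11) gives

$$R+\theta\le1.041(1+2.4\theta)e^{5\eta/2}.$$

We have $r_1\ge r_0+\theta\cosh\xi\eta\ge(1+\xi\theta)r_0$. Also

$$r_2(2\cosh\xi\eta-r_2)=1-\frac{\sinh^2\xi\eta}{\sinh^2\xi}\ge1-\eta^2,$$

so $2r_1r_2-\theta r_2^2\ge2r_0r_2+\theta(1-\eta^2)$. Put

$$I_1=\int_0^12r_0r_2e^{-5\eta/2}d\eta,\qquad I_2=\int_0^1r_0^2e^{-5\eta}d\eta.$$

Since $\int_0^1(1-\eta^2)e^{-5\eta/2}d\eta>0.3$, the second term in (14) is at least $0.96\min(I_1,1/8)$. For $\xi\ge3$, the first term is at least $0.37I_2$.

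The function $I_1$ decreases in $\xi$, because $1/(r_0r_2)=\xi\coth\xi\eta+\xi\coth\xi(1-\eta)$. The function $I_2$ increases. Both are integrals of sums of exponentials, and

$$I_1(3)>0.076,\quad I_1(4)>0.064,\quad I_1(5)>0.055,$$
$$I_2(3)>0.039,\quad I_2(4)>0.094,\quad I_2(5)>0.29.$$

For $\xi\le3$, the series gives $I_3\le I_3(3)<0.0614$, and $I_4\le1/3$. For $\xi\ge3$, the bound $1/(2\xi)-1/\xi^2\le1/16$ gives $I_3<0.0684$, and $I_4\le I_4(3)<0.163$. We obtain:

| $\xi$ | $(0,3]$ | $[3,4]$ | $[4,5]$ | $[5,\infty)$ |
|---|---|---|---|---|
| left side of (14) exceeds | 0.072 | 0.075 | 0.087 | 0.107 |
| right side of (14) is below | 0.070 | 0.074 | 0.074 | 0.074 |

This proves (14). □

# Part 2. Criticalities at most six

In this part $2<\ell\le6$.

## 9. Real bounds

Let $N=U''/U'$, and let $S=N'-N^2/2$ be the Schwarzian derivative of $U$. Let $N_\Phi$ and $S_\Phi$ be the same quantities for $\Phi$. Put $\kappa=1-1/\ell\le5/6$.

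By Lemma 4.1, $S\ge0$. So $N$ increases and $|U'|^{-1/2}$ is concave. Bounding the latter by its tangent line at $y$ and integrating $|U'|$ over $[y,1]$ gives

$$b(y)\le\frac1{1-y}-\frac{N(y)}2.\tag{15}$$

The functional equation gives

$$N=\Phi'\,N\circ\Phi+N_\Phi,\qquad N_\Phi=-a(N+\kappa b)\circ A,\tag{16}$$

$$S=(\Phi')^2S\circ\Phi+S_\Phi,\qquad S_\Phi=a^2\Big(S+\frac{1-\ell^{-2}}2b^2\Big)\circ A.\tag{17}$$

**Lemma 9.1.** *Let $n=-N(0)$.*

1. *$a<0.39$, $b(-a)\le1$ and $\ell\ge15a$. If $a\le0.3$, then $\ell\ge2+7a$.*
2. *On $J$ we have $-0.98a\le N\le N_\Phi\le0$, $\ 0\le S_\Phi\le S\le1.05a^2$, and $\Phi'\le0.0884$. Also $n\le0.29$ and $1\le b(0)\le1+n/2$.*
3. *$0\le Z''\le1.29a$ on $J$, and $Z''\le\min(0.9a,\,0.24)$ on $\Phi(J)$.*

*Proof.* **First bounds.** The last inequality in (5) gives $a<0.7$, so $b(-a)<2$. The left side of (2) is log-concave in $\ell$ and equals $2$ at $\ell=2$. Hence

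$$6a^2\le b(-a).\tag{18}$$

With (5) and (4), this gives $a\le0.46$, $b(-a)\le1.27$, and $b\le1.69$ on $A(J)$.

Let $L=\log(1/a)$. By (2),

$$Te^{-T}=aL\,b(-a)/2,\qquad T>L>0.77,\qquad\ell=2T/L\ge2eTa.\tag{19}$$

Thus $T>2.21$ and $\ell\ge12a$.

**Improvement.** Suppose that $a\le\bar a$ and $b\le B$ on $A(J)$. Then $\Phi'\le\epsilon$ on $J$ for any $\epsilon\ge B/12$. By (17), $S\le\sigma a^2$ for any $\sigma\ge B^2/(2(1-\bar a^2-\epsilon^2))$.

Suppose also that $N(-a)<-\nu a$. Where $-\nu a\le N\le0$, we have $N'\le(\sigma+\nu^2/2)a^2$. So $N(a^2)\le-\nu'a$ whenever

$$0<\nu'\le\nu-(1+\bar a)\bar a^2(\sigma+\nu^2/2).$$

Then (16) at $-a$, together with (15), gives

$$(1-\epsilon)\nu<\frac5{6(1-a^2)}-\frac7{12}\nu'a.$$

The right side is convex in $a$. Checking $a=0$ and $a=\bar a$ shows that this inequality is false for each of the following rows.

| $\bar a$ | $B$ | $\epsilon$ | $\sigma$ | $\nu$ | $\nu'$ |
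|---|---|---|---|---|---|
| 0.46 | 1.69 | 0.141 | 1.86 | 1.15 | 0.37 |
| 0.40 | 1.43 | 0.12 | 1.24 | 0.98 | 0.59 |

The first row gives $N\ge-1.15a$. By (15) and (18), the hypotheses of the second row then hold. So $N\ge-0.98a$. Hence $b(-a)\le1/(1+a)+0.49a\le1$, and $a<0.39$ by (18).

Treating $a\le0.2$ and $a\ge0.2$ separately, we get $aL\,b(-a)\le0.344$. So (19) gives $T>2.76$ and $\ell\ge15a$.

The tangent line bound $aL\le0.19+0.67a$ and concavity give $\log(2+7a)>3.5aL$ for $a\le0.3$. So the left side of (2) exceeds $1$ for $2\le\ell\le2+7a$. This proves item 1.

**Signs.** By (4), $b\ge0.57$ on $A(J)$. We have $\kappa\ge1/2$, and $\kappa\ge0.73$ if $a\ge1/4$. In either case $\kappa b\ge0.98a$, so $N_\Phi\le0$. Then $N(1)=N_\Phi(1)/(1-\tau)\le0$. Hence $N\le N_\Phi\le0$ and $|Z|\le1-y$ on $J$. In particular $b(0)\ge1$.

At $y=0$, (16) reads

$$(1+a)n=a\,b(0)\Big(1-\frac{1+\Phi(0)N(\Phi(0))}\ell\Big).\tag{20}$$

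The last factor lies in $[\kappa,0.9]$. Together with (15), this gives

$$\frac{a\kappa}{1+a}\le n\le\frac{0.9a}{1+0.55a}\le0.29.$$

By (15), $b\le1.325$ on $A(J)$. So $\Phi'\le1.325/15\le0.0884$, and (17) gives $S\le1.05a^2$. This proves item 2.

**The bounds on $Z''$.** We have $Z''=|N|+|Z|(S-N^2/2)$. This expression is nonnegative and increases with $|N|$, because $|ZN|<1$. Hence $Z''\le0.98a+0.57(1+a)a^2\le1.29a$.

The interval $\Phi(J)$ has length at most $0.123$. On it, $Z''\le n+0.13a^2\le0.9a$. Finally, (15), (16), the lower bound for $n$, and $\tau<e^{-2.76}$ give

$$|N(1)|\le\frac{5a(1-7a/12)}{6(1+a)(1-\tau)}\le0.193.$$

On $[0,1]$ we have $S\le0.16$ and $N'\le0.203$. So $Z''\le0.193+0.123(0.203+0.16)\le0.24$ on $\Phi(J)$. □

## 10. The eigenvalue equation

Let $\zeta$ be an eigenvalue of $D\mathcal R$ with $|\zeta|\ge1$. Then

$$\mathcal L(W_0,W_1)=\zeta(W_0,W_1)+c(W_*,W_*),$$

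with $W_0(1)=0$ and $(W_0,c)\ne0$. Put

$$H=W_0+\ell cZ,\quad K=H-H'(1)Z,\quad E=\zeta\Phi^*K,\quad g=\zeta H'(1)+\ell\zeta^2c,\quad G=gZ+E.$$

Both $K$ and $E$ vanish to second order at $1$. Eliminating $W_1$ and using (6), we get

$$\zeta^2H(y)+H(-ay)/a=G(y)-(\zeta+1)cy,\qquad H(1)=0.\tag{21}$$

Define

$$h=\frac{H(0)}a,\quad D=1+a\zeta^2,\quad e_1=\int_{-a}^0\Big(1+\frac ya\Big)H''dy,\quad e_2=\int_{-a}^0\frac yaH''dy.$$

Evaluating (21) and its derivative at $0$ and at $1$ gives

$$Dh=G(0),\qquad(\zeta^2-1)H'(0)=G'(0)-(\zeta+1)c,$$
$$H'(0)=(\zeta+1)c+h+e_1,\qquad\zeta^2H'(1)=g+h+e_2.$$

Eliminate $c$, $H'(0)$ and $H'(1)$, using the definition of $g$. The result is

$$\ell\zeta\big[G'(0)-(\zeta^2-1)(h+e_1)\big]=(\zeta+1)\big[(\zeta-1)g-h-e_2\big].\tag{22}$$

Differentiating (21) twice gives

$$\zeta^2H''=gZ''+E''-aH''\circ A,\qquad\zeta^2K''=E''-aH''\circ A-(h+e_2)Z''.\tag{23}$$

Let $k=\max_{\Phi(J)}|K''|$ and $e_0=\frac a2\max_J|H''|$, so that $|e_1|,|e_2|\le e_0$. We have

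$$E''/\zeta=K''(\Phi)\Phi'-K'(\Phi)N_\Phi+K(\Phi)(N_\Phi^2/2-S_\Phi)/\Phi'.$$

Since $\Phi$ is concave, $1-\Phi\le(1-y)\Phi'$. So Lemma 9.1 gives

$$|E''|\le|\zeta|k\,\Phi'\big[1+(1-y)|N|+0.08(1-y)^2\big].\tag{24}$$

**Proposition 10.1.** *If $2<\ell\le6$, then $D\mathcal R$ has no eigenvalue of modulus one.*

*Proof.* Let $|\zeta|=1$. By (24) and $\Phi'(0)\le1.145a/\ell$,

$$\max_J|E''|\le0.15k,\qquad(1+a)\int_0^1|E''|\le1.87ak/\ell.$$

Also $|E(0)|\le k\Phi'(0)/2\le0.04k$. So (23) and $Dh=G(0)$ give

$$e_0\le\frac{a(1.29a|g|+0.15k)}{2(1-a)},\qquad|h|\le\frac{|g|+0.04k}{1-a},$$
$$k\le0.15k+2e_0+\min(0.9a,0.24)(|h|+e_0).$$

Solving these linear inequalities, we find

$$\begin{aligned}&k\le2.6a|g|,&&e_0\le1.2a^2|g|&&\text{if }a\le0.3,\\&k\le1.04|g|,&&e_0\le0.541a|g|&&\text{if }a\le0.39.\end{aligned}\tag{25}$$

If $g=0$, then $H=0$ and $c=0$, which is excluded. So we may take $g=1$. Multiply (22) by $D$, and put $x=|\zeta^2-1|$.

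On the left, the contribution of $Z$ to $DG'(0)-(\zeta^2-1)G(0)$ is

$$\zeta^2\big(aZ'(0)-Z(0)\big)+\big(Z(0)+Z'(0)\big).$$

Here $Z(0)+Z'(0)=1-(1+n)/b(0)\le0$. So the modulus of this contribution is at least $(1+a)Z'(0)$, which is at least $1+0.71a/\ell$ by (20). The contribution of $E$ is

$$-\int_0^1\big[1-y+\zeta^2(a+y)\big]E''dy,$$

which has modulus at most $1.87ak/\ell$.

Put $u=1+Z(0)\in[0,1]$. The right side is

$$(\zeta+1)(\zeta-u)+a\zeta^2(\zeta^2-1)-(\zeta+1)(E(0)+De_2),$$

and $|(\zeta+1)(\zeta-u)|=|\zeta^2+(1-u)\zeta-u|\le2$. Therefore

$$\ell(1-x|D|e_0)+0.71a-1.87ak\le2+ax+0.08k+2|D|e_0.\tag{26}$$

*Case $a\le0.3$.* We have $x\le2$, $|D|\le1.3$, $x|D|\le2$ and $\ell\ge2+7a$. By (25), inequality (26) implies $5.5\le12.8a+16.8a^2$. This is false.

*Case $0.3\le a\le0.39$.* The identity $|D|^2+ax^2=(1+a)^2$ gives

$$x|D|\le\frac{(1+a)^2}{2\sqrt a}\le1.55,\qquad ax+2|D|e_0\le(1+a)\sqrt{a+4e_0^2}\le2.8a.$$

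With $\ell\ge15a$, inequality (26) implies $10.96a-12.6a^2\le2.084$. The left side is concave and exceeds $2.15$ at both endpoints. This is again a contradiction. □

# Part 3. Hyperbolicity of the Fibonacci cycle

## 11. Criticalities close to two

**Proposition 11.1.** *For $\ell>2$ close to $2$ there is exactly one Fibonacci fixed point. At this point $D\mathcal R$ has exactly one eigenvalue with $|\zeta|\ge1$, counted with multiplicity, and that eigenvalue is positive.*

*Proof.* By (2) and $b(-a)\le1$,

$$\ell-2\ge\frac{2\log2}{\log(1/a)}.\tag{27}$$

So $a\to0$ as $\ell\to2$, uniformly over all fixed points. By the Koebe distortion theorem, $V=U/|U'(1)|$ tends to $1-y$ in $\mathcal B(2)$.

**Existence and uniqueness.** Consider $V\in\mathcal B(2)$ near $1-y$, with $V(1)=0$ and $V'(1)=-1$. Put $\Phi_V=(V(-ay)/V(-a))^{1/\ell}$. We can write $\Phi_V=1+a\Psi$, with $\Psi$ analytic in $(a,\ell,V)$. At $a=0$, $\Psi$ is a nonzero multiple of $y-1$.

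So the map $V\mapsto V\circ\Phi_V/\Phi_V'(1)$ extends analytically to $a=0$, where it is the constant map with value $1-y$. By the implicit function theorem it has a unique fixed point $V_{a,\ell}$ near $1-y$, for $|a|\le a_0$ and $\ell$ near $2$.

For $a>0$, a multiple of $V_{a,\ell}$ is a Fibonacci fixed point exactly when (2) holds. That is,

$$(\ell/2-1)\log(1/a)-\log(\ell/B(a,\ell))=0,$$

where $B=-V_{a,\ell}'(-a)/V_{a,\ell}(-a)$ is analytic and $B(0,\ell)=1$. The left side tends to $+\infty$ as $a\to0$. It is negative at $a_0$ when $\ell$ is near $2$. At any zero, its derivative in $a$ is

$$-\frac{\log(\ell/B)}{a\log(1/a)}+O(1),$$

which is negative if $a_0$ is small. So there is exactly one zero.

**Eigenvalues with $|\zeta|\ge1/a$.** As $\ell\to2$, we have $\Phi\to1$ and $\Phi'/a\to1/2$. So $a\mathcal L$ converges in norm on $\mathcal B(2)^2$ to

$$(W_0,W_1)\mapsto(0,\ 2W_1(1)-W_0(0)).$$

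This operator has rank one and eigenvalue $2$. Hence $\mathcal L$ has exactly one eigenvalue with $|\zeta|\ge1/a$. It is simple, real, and asymptotic to $2/a$.

**Eigenvalues with $1\le|\zeta|\le1/a$.** We use the notation of section 10, and put $M=|g|+|h|$. By (23) and (24), both $k$ and $\max_J|H''|$ are $O(aM/|\zeta|^2)$. In particular $M\ne0$. Moreover

$$Dh=G(0)=-g+O(aM),\qquad G'(0)=g+O(aM).$$

Thus $M=O(|\zeta h|)$, and we may take $h=-1$. Then $g$ and $G'(0)$ both equal $D+O(a|\zeta|)$. Dividing (22) by $\zeta^3$ gives

$$\ell=\zeta^{-1}+\zeta^{-2}+a\zeta+O(a).$$

The function $|\zeta|^{-1}+|\zeta|^{-2}+a|\zeta|$ is convex in $|\zeta|$, so it is at most $2+a$ in our range. Thus $\ell\le2+O(a)$, which contradicts (27). □

## 12. Proof of Theorems 1 and 2

Let $\mathcal F$ be the set of triples $(\ell,\lambda,U)$, where $\ell>2$ and $(\lambda,U)$ is a Fibonacci fixed point of criticality $\ell$. By Propositions 8.1 and 10.1, at each point of $\mathcal F$ the compact operator $D\mathcal R$ has no spectrum on the unit circle.

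By the implicit function theorem, each such fixed point of $\mathcal R$ has a locally unique continuation, which is real and analytic in $\ell$. The continuation satisfies Definition 1.1, because monotonicity and disjointness are open conditions. So the projection $\mathcal F\to(2,\infty)$ is a local homeomorphism. It is proper by Lemma 4.2, so it is a finite covering. By Proposition 11.1 it has exactly one sheet. Together with Lemma 4.1, this proves Theorem 1.

The number of eigenvalues outside the closed unit disc, counted with multiplicity, is locally constant in $\ell$. By Proposition 11.1 it equals one. This eigenvalue is real by symmetry. It is continuous in $\ell$ and positive near $\ell=2$, so it is always larger than one. This proves Theorem 2. □

## 13. Further developments and open questions

The main remaining question is the global one.

**Conjecture 1.** *For every real $\ell>2$, the renormalizations of every analytic Fibonacci map of the form considered in section 1 converge to the Fibonacci cycle.*

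For even $\ell$ this is known ([vSN], [Sm]). For other $\ell$, our results do not exclude periodic orbits of $\mathcal R$ of period two or more, or other recurrent orbits far from the fixed point. Lemma 5.1 holds for any bi-infinite sequence of univalent maps satisfying (1). Self-similarity enters the estimates through Proposition 7.1 and section 9, and these would need nonstationary versions.

## References

[Bu] X. Buff, *Fibonacci fixed point of renormalization*, Ergodic Theory Dynam. Systems 20 (2000).

[CEL] P. Collet, J.-P. Eckmann and O. Lanford, *Universal properties of maps on an interval*, Comm. Math. Phys. 76 (1980).

[CS] J. Cruz and D. Smania, *Renormalization for critical orders close to 2N*, arXiv:1001.1271.

[DG] A. Dudko and D. Gaidashev, *Wild attractors for Fibonacci maps*, arXiv:2406.19019.

[DH] A. Douady and J. Hubbard, *A proof of Thurston's topological characterization of rational functions*, Acta Math. 171 (1993).

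[E1] H. Epstein, *Fixed points of composition operators II*, Nonlinearity 2 (1989).

[E2] H. Epstein, *Existence and properties of p-tupling fixed points*, arXiv:math-ph/0004001.

[GY] I. Gorbovickis and M. Yampolsky, *Renormalization for unimodal maps with non-integer exponents*, arXiv:1702.01214.

[LSvS] G. Levin, W. Shen and S. van Strien, *Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps*, arXiv:1902.06732.

[LM] M. Lyubich and J. Milnor, *The Fibonacci unimodal map*, J. Amer. Math. Soc. 6 (1993).

[Ma] M. Martens, *The periodic points of renormalization*, Ann. of Math. 147 (1998).

[dMvS] W. de Melo and S. van Strien, *One-Dimensional Dynamics*, Springer, 1993.

[Sm] D. Smania, *Puzzle geometry and rigidity: the Fibonacci cycle is hyperbolic*, arXiv:math/0203164; J. Amer. Math. Soc. 20 (2007).

[vSN] S. van Strien and T. Nowicki, *Polynomial maps with a Julia set of positive Lebesgue measure: Fibonacci maps*, preprint, 1994.

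[Ts] M. Tsujii, *A simple proof for monotonicity of entropy in the quadratic family*, Ergodic Theory Dynam. Systems 20 (2000).
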